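\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jj}{\mathbf{j}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ham}{ham}

\begin{document}

\title[No generic rate for Berry's cancellation]{No generic rate for Berry's cancellation\\ or for Weyl's law on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
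\subjclass[2020]{60G60, 58J50, 35P20, 53C22, 37J40}
\keywords{Nodal length, Berry's cancellation, band-limited functions, Weyl's law, generic metrics}

\begin{abstract}
We study the variance of the nodal length of Gaussian combinations of Laplace eigenfunctions with frequencies in $(\lambda,\lambda+\eta]$ on a closed surface. For $\eta=1$ its natural size is $\lambda$, while Berry's random wave model suggests $\log\lambda$. We prove that it is $o(\lambda)$ for a Baire generic smooth metric, and that no better bound holds generically. Among metrics with an elliptic closed geodesic, the variance generically exceeds any prescribed function $o(\lambda)$ on a set of frequencies of upper density one. For $\eta=\lambda^\beta$ its generic upper growth exponent in this class is $1-3\beta$ when $\beta<1/3$, and the growth is at most logarithmic when $\beta\ge1/3$. We also show that the Duistermaat--Guillemin remainder $o(\lambda)$ in Weyl's law is generically optimal in the same class, which rules out a power saving for Baire generic metrics. The proofs rest on the density of metrics with an open set of closed geodesics, and on an analysis of the second Wiener chaos for those metrics.
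\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nodal sets and Berry's random wave model}
Let $M$ be a closed, connected, orientable surface with a smooth metric $g$. Let $\{\varphi_j\}$ be a real orthonormal basis of $L^2(M)$ with
\[
\Delta_g\varphi_j+\lambda_j^2\varphi_j=0 .
\]
We call the numbers $\lambda_j\ge0$ the frequencies. Berry \cite{Be77} proposed to model an eigenfunction of large frequency $\lambda$ by the planar Gaussian field with covariance $J_0(\lambda|x-y|)$. Since $J_0(r)^2$ decays like $1/r$, one would expect the length of the zero set of this field in a fixed domain to have variance of order $\lambda$. Berry \cite{Be02} found that the term of order $\lambda$ is absent and that the variance has order $\log\lambda$; see \cite{NPR} for a proof. This is known as \emph{Berry's cancellation}.

\subsection{Random spherical harmonics}
Wigman \cite{W} proved that the nodal length of a random spherical harmonic of degree $n$ has variance $\frac1{32}\log n+O(1)$. A similar cancellation occurs on the square torus \cite{KKW}. On the sphere it is explained by the vanishing of the second Wiener chaos of the nodal length \cite{MRW}, which depends on the symmetries of the surface. Wigman suggested in \cite{W} that the cancellation should persist for random combinations of eigenfunctions on a generic manifold. Todino \cite{To}, whose paper is our starting point, records the same expectation. Working on the round sphere, she asks whether the variance changes gradually as the frequency window widens.

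\subsection{Band-limited functions}
On a general surface one takes, following Zelditch \cite{Z}, a Gaussian combination of the eigenfunctions with $\lambda<\lambda_j\le\lambda+\eta$. The case $\eta=1$ is called monochromatic. For this case Canzani and Hanin \cite{CH} bounded the variance of the nodal length by $O(\lambda^{3/2})$ under a non-focusing assumption. Stecconi and Todino \cite{ST2} recently obtained $O(\lambda/\log\lambda)$ on surfaces without conjugate points, and they leave the true order open. Berry's logarithmic law is known in small shrinking balls \cite{DNPR}.

\subsection{The remainder in Weyl's law}
The problem is tied to the size of
\[
\mathcal W(\lambda)=\#\{j:\lambda_j\le\lambda\}-\frac{\operatorname{Area}(M)}{4\pi}\lambda^2 .
\]
One always has $\mathcal W(\lambda)=O(\lambda)$ \cite{Ho}. Duistermaat and Guillemin \cite{DG} proved $\mathcal W(\lambda)=o(\lambda)$ when closed geodesics have measure zero, which is a Baire generic condition. A bound $O(\lambda^{1-\delta})$ for Baire generic metrics has been widely expected; see the introduction of \cite{CG1}. Canzani and Galkowski \cite{CG2} later proved a logarithmic improvement for metrics that are typical in a measure-theoretic sense, and argued heuristically that such improvements are unlikely to be Baire generic.

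We determine the best bound valid for Baire generic metrics in both problems.

\section{Main Results}

\subsection{Nodal length for band-limited functions on a generic surface}
Let $\cG$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. A property is \emph{generic} in an open subset of $\cG$ if it holds on a countable intersection of open dense subsets of that set. A primitive closed geodesic is \emph{elliptic} if its linearized return map has non-real eigenvalues. Put
\[
\cE=\{g\in\cG:\ g\text{ has an elliptic closed geodesic}\}.
\]
This set is open, even for the $C^2$ topology. It is nonempty for every $M$, since one can insert the equatorial band of a suitable ellipsoid of revolution. Contreras and Mazzucchelli \cite{CM} showed that a $C^2$-generic metric either has an elliptic closed geodesic or has an Anosov geodesic flow. In particular $\cE$ is $C^2$-dense on the sphere and on the torus.

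Throughout, $\eta=\eta(\lambda)$ is a measurable function with $1\le\eta=o(\lambda)$, and $I=(\lambda,\lambda+\eta]$. We consider
\[
F_\lambda=\sqrt{\frac{2\pi}{\lambda\eta}}\sum_{\lambda_j\in I}a_j\varphi_j,
\qquad \cL_\lambda=\operatorname{len}\big(F_\lambda^{-1}(0)\big),
\]
where the $a_j$ are independent standard Gaussian variables. Let $v_j=(\varphi_j,\lambda^{-1}\nabla\varphi_j)$. The covariance of the vector $(F_\lambda,\lambda^{-1}\nabla F_\lambda)$ is
\[
\Gamma_\lambda(x,y)=\frac{2\pi}{\lambda\eta}\sum_{\lambda_j\in I}v_j(x)\otimes v_j(y),
\qquad \Sigma_\lambda(x)=\Gamma_\lambda(x,x).
\]
We write these as $3\times3$ matrices in orthonormal frames. For Berry's model the analogue of $\Sigma_\lambda$ is $\Sigma_0=\diag(1,\frac12,\frac12)$. A set $E\subset[1,\infty)$ has \emph{upper density one} if $\limsup_{\Lambda\to\infty}|E\cap[1,\Lambda]|/\Lambda=1$.

\begin{theorem}\label{main}
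\textup{(a)} For generic $g\in\cG$, as $\lambda\to\infty$,
\[
\Var(\cL_\lambda)=o\Big(\frac{\lambda}{\eta^3}\Big)+O\Big(\log\frac\lambda\eta\Big).
\]
\textup{(b)} Suppose that $\eta=o(\sqrt\lambda)$, and let $\varepsilon(\lambda)$ be any positive measurable function tending to zero. For generic $g\in\cE$,
\[
\Var(\cL_\lambda)>\varepsilon(\lambda)\,\frac{\lambda}{\eta^3}
\]
for all $\lambda$ in a set of upper density one.
\end{theorem}

\begin{theorem}\label{weyl}
Let $\varepsilon(\lambda)$ be any positive measurable function tending to zero. For generic $g\in\cE$, we have $|\mathcal W(\lambda)|>\varepsilon(\lambda)\lambda$ for all $\lambda$ in a set of upper density one.
\end{theorem}

\subsection{Phase transition and Berry's cancellation}
Take first $\eta=1$. Theorem \ref{main}(a) confirms that the term of order $\lambda$ cancels on a generic surface. By part (b), no fixed rate better than $o(\lambda)$ holds for generic metrics on any $M$, even if one discards a set of frequencies of density zero. In particular the logarithmic law is not generic. In the same way, Theorem \ref{weyl} excludes a generic power saving, and a generic logarithmic saving, in Weyl's law.

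For wider windows there is a gradual transition. The choice $\varepsilon(\lambda)=1/\log(1+\lambda)$ gives the following.

\begin{corollary}
Fix $\beta\in[0,1)$ and let $\eta=\lambda^\beta$. For generic $g\in\cE$,
\[
\limsup_{\lambda\to\infty}\frac{\log\Var(\cL_\lambda)}{\log\lambda}=1-3\beta\quad\text{if }\beta<\tfrac13,
\qquad
\Var(\cL_\lambda)=O(\log\lambda)\quad\text{if }\beta\ge\tfrac13 .
\]
\end{corollary}

The lower bounds concern Baire category, not measure-theoretic notions of a typical metric. They do not apply to negatively curved surfaces, which lie outside $\cE$.

When $\eta\to\infty$, our proof gives
\begin{equation}\label{every}
\Var(\cL_\lambda)=O\big(\lambda\eta^{-3}+\log(\lambda/\eta)\big)
\end{equation}
for every metric. For $\eta=\lambda/\log\lambda$ this is $O(\log\log\lambda)$. Hence the asymptotic $\frac1{32}\log\lambda$, stated in \cite[Theorem 2.1]{To} for all growing sublinear windows on the round sphere, cannot hold in that whole range. The covariance there contains a factor of the form $\sin r/r$, with $r$ comparable to $\eta\,d(x,y)$. This factor is replaced by $1$ in \cite[Appendix A]{To}, although it decays at distances beyond $1/\eta$.

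\subsection{Interpretation in terms of Wiener--It\^o chaoses}
If $\Sigma_\lambda$ is everywhere positive definite, then $\cL_\lambda$ is square integrable and has a chaos expansion $\sum_q\cL_\lambda[q]$ in which only even $q$ occur; see \cite{ST1}. Put $d_\lambda=\sup_x\|\Sigma_\lambda(x)-\Sigma_0\|$, in operator norm. We work under the nondegeneracy condition
\begin{equation}\label{N}
\limsup_{\lambda\to\infty}d_\lambda\le\tfrac14 .
\end{equation}
We shall see that it holds on an open dense set of metrics, and for every metric if $\eta\to\infty$. Under this condition the higher chaoses are at most logarithmic.

\begin{proposition}\label{high}
If \eqref{N} holds, then $\sum_{q\ge4}\Var(\cL_\lambda[q])=O(\log(\lambda/\eta))$.
\end{proposition}

Large fluctuations must therefore come from the second chaos. As observed in \cite{ST1}, this component reflects the anisotropy of the field. We create anisotropy with a tube of closed geodesics.

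Let $SM$ be the unit tangent bundle, identified with the unit cotangent bundle. Write $\langle\cdot\rangle_x$ for the average over the circle $S_xM$, and $\theta$ for an angle on that circle. We call a metric \emph{resonant} if there are $T\ge8\pi$ and an open set $\Omega\subset SM$, invariant under the geodesic flow and under $\xi\mapsto-\xi$, such that:
\begin{enumerate}
\item[(R1)] all orbits in $\Omega$ have minimal period $T$ and the same Maslov index $\nu$, the number of conjugate points in $(0,T]$;
\item[(R2)] the periodic points outside $\Omega$ form a null set;
\item[(R3)] $\kappa(x):=|\langle\one_\Omega\,e^{2i\theta}\rangle_x|$ is positive on a set of positive area.
\end{enumerate}
For such a metric put
\[
\omega=2\pi/T\le\tfrac14,\qquad \alpha=\pi\nu/2,\qquad \mu_n=(2\pi n+\alpha)/T\quad(n\in\Z).
\]
We say that $\lambda$ is \emph{$\delta$-good} if $\lambda$ and $\lambda+\eta$ are at distance at least $\delta$ from every $\mu_n$, and $\eta$ is at distance at least $\delta$ from $\omega\Z$.

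\begin{proposition}\label{second}
Assume \eqref{N}.

\textup{(a)} We have $\Var(\cL_\lambda[2])=O(\lambda d_\lambda^2/\eta+\eta/\lambda)$.

\textup{(b)} If $g$ is resonant, $\eta=o(\sqrt\lambda)$ and $\delta>0$, there is $c>0$ such that $\Var(\cL_\lambda[2])\ge c\lambda/\eta^3$ for all large $\delta$-good $\lambda$.
\end{proposition}

\subsection{On the proof of Theorem \ref{main}}
Resonant metrics are highly degenerate. They affect generic metrics because of the following result.

\begin{proposition}\label{dense}
Resonant metrics are $C^\infty$-dense in $\cE$.
\end{proposition}

A large variance at a given frequency persists under small changes of the metric, so a Baire argument completes the proof. This scheme follows Kaloshin's work \cite{Ka} on the generic growth of periodic orbits.

For area-preserving maps, open sets of periodic points can be created near an elliptic point \cite{GTS,GT}. We include a short proof of the version we need. The difficulty is to obtain such a perturbation from a Riemannian metric, since the theorem of Klingenberg and Takens \cite{KT} controls only a finite jet of the return map. The first variation of the return map under a conformal change is a Radon transform with a limited range of angles, and it is not surjective. However, we only need to prescribe the return map up to conjugacy, and the iterates of an irrational rotation supply the missing angles. We then combine Beylkin's form of Radon inversion \cite{Bey} with the Nash--Moser theorem. The use of Nash--Moser with a Radon transform goes back to Guillemin's construction of Zoll metrics \cite{Gu}. Conformal perturbations have also recently been used to obtain positive Liouville entropy near the round sphere \cite{PLE}.

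On the spectral side, closed geodesics of positive measure add an oscillating term to the local Weyl law. This phenomenon is described in \cite{SV}, and we prove the form of it that we use.

\subsection{Plan of the paper}
Section \ref{sec:formula} gives a formula for the second chaos and states three lemmas on the covariance. Section \ref{sec:proof} deduces the two theorems. Propositions \ref{dense} and \ref{second} are proved in Sections \ref{sec:dense} and \ref{sec:second}. Appendix \ref{app:cov} proves the covariance lemmas. Appendix \ref{app:tech} contains the proof of Proposition \ref{high} and the Nash--Moser argument.

\section{An explicit integral formula for the second chaos}\label{sec:formula}

\subsection{First moment and second chaos of the nodal length}
For a positive definite $3\times3$ matrix $\Sigma$, let $p_\Sigma$ be the centred Gaussian density with covariance $\Sigma$, and put
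\[
\Phi(\Sigma)=\int_{\R^2}|w|\,p_\Sigma(0,w)\,dw .
\]
The function $\Phi$ is smooth, homogeneous of degree zero, and invariant under $O(2)$ acting on the last two coordinates. Let $\Phi'(\Sigma)$ be the symmetric matrix with $d\Phi_\Sigma(B)=\tr(\Phi'(\Sigma)B)$. Invariance and homogeneity give
\begin{equation}\label{phi0}
\Phi'(\Sigma_0)=c_0\diag(-1,1,1)
\end{equation}
for a constant $c_0$. If $\Sigma_\lambda>0$ everywhere, the Kac--Rice formula \cite{AW} reads
\begin{equation}\label{KR}
\E[\cL_\lambda]=\lambda\int_M\Phi(\Sigma_\lambda(x))\,dx .
\end{equation}

Write $\cL_\lambda[2]=\sum_{i,j}Q_{ij}(a_ia_j-\delta_{ij})$ with $Q$ symmetric. For a symmetric matrix $B$, give the vector $a=(a_j)$ the covariance $\mathrm{Id}+tB$. The logarithmic derivative of its density at $t=0$ is $\frac12(\langle Ba,a\rangle-\tr B)$, so the derivative of the mean nodal length is $\tr(QB)$. We can also compute this derivative from \eqref{KR}, applied to the perturbed field. Comparing the two, we get
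\begin{equation}\label{Q}
Q_{ij}=\frac{2\pi}{\eta}\int_M\big\langle\Phi'(\Sigma_\lambda)v_i,v_j\big\rangle\,dx,
\qquad \Var(\cL_\lambda[2])=2\sum_{i,j}Q_{ij}^2 .
\end{equation}

\subsection{The covariance at high frequency}
We use freely the standard bound \cite{Ho}
\begin{equation}\label{unit}
\sum_{s\le\lambda_j\le s+1}|\nabla^k\varphi_j(x)|^2=O\big((1+s)^{2k+1}\big),\qquad s\ge0 .
\end{equation}
Let $\mathcal R$ be the set of metrics for which, at every point $x$, the initial directions of geodesic loops form a null subset of $S_xM$. Sogge and Zelditch \cite[Lemma 6.1]{SZ} proved that this property is generic in $\cG$. The next three lemmas are proved in Appendix \ref{app:cov}.

\begin{lemma}\label{uniform}
For every metric, $d_\lambda=O(1/\eta+\eta/\lambda)$. For $g\in\mathcal R$, $d_\lambda=o(1/\eta)+O(\eta/\lambda)$. Condition \eqref{N} holds on an open set $\mathcal O\supset\mathcal R$.
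\end{lemma}

For a resonant metric, let $m(x)=\langle\one_\Omega\rangle_x$ and define
\[
S(x)=\begin{pmatrix}m(x)&0\\0&\langle\one_\Omega\,\xi\otimes\xi\rangle_x\end{pmatrix},
\qquad
\psi(s)=\frac\omega2-(s-\mu_n)\quad\text{for }\mu_n\le s<\mu_{n+1}.
\]
Note that $0\le S(x)\le\Sigma_0$.

\begin{lemma}\label{resonant}
Let $g$ be resonant, $\eta=o(\sqrt\lambda)$ and $\delta>0$. Then
\[
\frac{2\pi}{\lambda}\sum_{s_1<\lambda_j\le s_2}v_j\otimes v_j=(s_2-s_1)\Sigma_0+\big(\psi(s_2)-\psi(s_1)\big)S+o(1)\quad\text{in }L^1(M),
\]
uniformly over $\lambda\le s_1<s_2\le\lambda+\eta$ with $s_1,s_2$ at distance at least $\delta$ from every $\mu_n$. Moreover, as $\lambda\to\infty$ at distance at least $\delta$ from every $\mu_n$,
\begin{equation}\label{twoterm}
\mathcal W(\lambda)=\frac{\lambda\,\psi(\lambda)}{2\pi}\int_Mm\,dx+o(\lambda).
\end{equation}
\end{lemma}

\begin{lemma}\label{L4}
For every metric, with $|\cdot|$ the Hilbert--Schmidt norm,
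\[
\iint_{M\times M}|\Gamma_\lambda(x,y)|^4\,dx\,dy=O\big(\lambda^{-2}\log(\lambda/\eta)\big).
\]
\end{lemma}

\section{Asymptotics for the variance: Proof of Theorems \ref{main} and \ref{weyl}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Under \eqref{N}, Propositions \ref{high} and \ref{second}(a) give
\[
\Var(\cL_\lambda)=O\big(\lambda d_\lambda^2/\eta+\log(\lambda/\eta)\big).
\]
By Lemma \ref{uniform}, this proves (a) for all $g\in\mathcal R$, and it also proves \eqref{every}.

For (b), let $E(g)$ be the set of $\lambda\ge1$ such that neither endpoint of $I$ is a frequency, $\Sigma_\lambda>0$ everywhere, and $\Var(\cL_\lambda[2])>\varepsilon(\lambda)\lambda/\eta^3$. When the endpoints are not frequencies, the kernel of the spectral projector for $I$ depends continuously on $g$ in $C^\infty(M\times M)$. By \eqref{Q}, the set $\{g:\lambda\in E(g)\}$ is therefore open for each $\lambda$. By Fatou's lemma, $g\mapsto|E(g)\cap[1,\Lambda]|$ is lower semicontinuous. Hence
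\[
U_k=\big\{g\in\cE:\ |E(g)\cap[1,\Lambda]|>(1-1/k)\Lambda\text{ for some }\Lambda>k\big\}
\]
is open. The conclusion of (b) holds on $\bigcap_kU_k$, so it remains to show that $U_k$ is dense in $\cE$.

Let $V\subset\cE$ be open and nonempty. Since $\mathcal O$ is open and dense, we may assume $V\subset\mathcal O$. By Proposition \ref{dense}, $V$ contains a resonant metric $g$, of period $T$. Choose $\sigma_0\in(0,1)$ so that $g_\sigma=\sigma^2g\in V$ for $\sigma\in[1,1+\sigma_0]$. The metric $g_\sigma$ is resonant, with period $\sigma T$ and the same $\alpha$.

Call $\lambda$ exceptional for $\sigma$ if it is not $\delta$-good for $g_\sigma$, or if an endpoint of $I$ is a frequency of $g_\sigma$. For fixed $\lambda$, the second possibility occurs for countably many $\sigma$. The first requires one of
\[
\sigma T\lambda-\alpha,\qquad\sigma T(\lambda+\eta)-\alpha,\qquad\sigma T\eta
\]
to lie within $2T\delta$ of $2\pi\Z$. These are affine functions of $\sigma$ with slopes at least $T$. So each $\lambda$ is exceptional for a set of $\sigma$ of measure at most $C\delta$, where $C$ depends only on $T$.

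Choose $\delta$ with $C\delta/\sigma_0<1/k$. By Fubini's theorem and Fatou's lemma, there is a $\sigma$ whose exceptional set has lower density less than $1/k$. By Proposition \ref{second}(b), every large $\lambda$ outside this set belongs to $E(g_\sigma)$. Thus $g_\sigma\in U_k\cap V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Now let $E(g)$ be the set of $\lambda\ge1$ that are not frequencies and satisfy $|\mathcal W(\lambda)|>\varepsilon(\lambda)\lambda$. The corresponding sets $U_k$ are open, as before. Let $g$ be resonant and let $\delta$ be small. The set of $\lambda$ at distance at least $\delta$ from every $\mu_n$ and with $|\psi(\lambda)|\ge\delta$ has density $1-4\delta/\omega$. By \eqref{twoterm}, it follows that $E(g)$ has density one. So $U_k$ contains every resonant metric in $\cE$, and it is dense by Proposition \ref{dense}.
\end{proof}

\section{Open sets of closed geodesics: Proof of Proposition \ref{dense}}\label{sec:dense}

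\subsection{The return map}\label{sec:return}
Let $\gamma$ be a primitive closed geodesic of length $l$. Fermi coordinates give an immersion of a cylinder $(\R/l\Z)\times(-y_0,y_0)$ into $M$. The metric pulls back to $a(t,y)^2dt^2+dy^2$, where $a=1-\frac12K(t)y^2+O(y^3)$ and $K$ is the curvature along $\gamma$.

The geodesic has finitely many multiple points. Inside any given arc we can therefore choose a compact parameter interval $J^*\subset(0,l)$ free of them. If $y_0$ is small, every smooth function $u$ compactly supported in the interior of $J^*\times(-y_0,y_0)$ is the pullback of a function on $M$ supported in the image of that box. The geodesics of $(1+u)g$ close to $\gamma$, parametrized by $t$, are the trajectories of
\[
H_u(t,y,p)=-a(t,y)\sqrt{1+u(t,y)-p^2}.
\]
The return map $f_u$ is the time-$l$ map of $H_u$. It is an area-preserving map of $z=(y,p)$, defined near $0$. Put $L=Df_0(0)$. For $u=0$, the $y$-component of the linearized trajectory starting at $z$ has the form $\langle\jj(t),z\rangle$ with $\jj(t)\in\R^2$, and the Wronskian identity gives $\det(\jj,\jj')=1$.

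For a family $\phi_s$ of area-preserving embeddings of a disc, let $\ham(\phi)$ be the function $k$, defined up to a constant, such that $\partial_s\phi_s=D\phi_s\cdot(\partial_pk,-\partial_yk)$. The chain rule and Duhamel's formula give
\begin{equation}\label{ham}
\ham(\phi\circ\phi')=\ham(\phi)\circ\phi'+\ham(\phi'),\qquad
\ham(f_u)(z)=\int_0^l(\partial_sH_{u_s})(t,z(t))\,dt,
\end{equation}
where $z(t)$ is the trajectory starting at $z$. We record two consequences at $u=0$.
\begin{enumerate}
\item[(i)] If $u_s=s\,c(t)y$ near $y=0$, then $\ham(f_u)=-\frac12\int c(t)\langle\jj(t),z\rangle\,dt+O(|z|^2)$. The vectors $\jj(t)$, $t\in J^*$, span $\R^2$. So $\partial_sf_{u_s}(0)$ can be any vector.
\item[(ii)] If $u_s=s\,c(t)y^2$ near $y=0$, with $0\le c\not\equiv0$, then $\gamma$ remains a geodesic and $\ham(f_u)$ has a definite Hessian at $0$. Suppose that $\gamma$ is elliptic, and use symplectic coordinates in which $L$ is the rotation by $\vartheta$. The derivative of $\tr Df_{u_s}(0)$ is $\pm\sin\vartheta$ times the trace of that Hessian, so it is nonzero. An arbitrarily small perturbation thus makes $L$ conjugate to an irrational rotation.
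\end{enumerate}

\subsection{Discs of periodic points}

\begin{lemma}\label{island}
Let $f$ be a smooth area-preserving map defined near $0\in\R^2$, with $f(0)=0$ and $Df(0)$ conjugate to an irrational rotation. Let $D$ be a neighbourhood of $0$, and let $N\ge1$. There are smooth area-preserving maps $\tilde f$, arbitrarily $C^N$-close to $f$ and equal to $f$ outside $D$, with an open disc of periodic points. These points have a common minimal period, larger than $N$, and their orbits lie in $D$.
\end{lemma}

\begin{proof}
We use the Birkhoff normal form. In suitable symplectic coordinates near $0$, let $A=|z|^2/2$ be the action and $\vartheta$ the angle. Then $f=f_*\circ\phi$, where $f_*(A,\vartheta)=(A,\vartheta+h'(A))$ for a polynomial $h$, and $\phi=\mathrm{id}+O(|z|^{N+2})$. Cut off the generating function of $\phi$ in a disc of radius $r$. This changes $\phi$ by $o(1)$ in $C^N$ as $r\to0$. We may therefore assume that $f=f_*$ near $0$.

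After a small compactly supported change of $h$, there is a small $A_0>0$ such that $h''(A_0)\ne0$ and the rotation $R$ by the angle $h'(A_0)$ has finite order $q$. Near $A_0$ we can write
\[
h(A)-h'(A_0)A=\mathrm{const}\pm\tfrac12X(A)^2,\qquad X(A_0)=0,\quad X'(A_0)\ne0 .
\]
Put $Y=\vartheta/X'(A)$. Then $dX\wedge dY=dA\wedge d\vartheta$ near $(A_0,0)$. Choose a smooth $R$-invariant function $V$, supported in a thin annulus around $\{A=A_0\}$, that equals $\pm\frac12Y^2$ near $(A_0,0)$, with the same sign. Let $\phi^t_s$ be the Hamiltonian flow of $h(A)-h'(A_0)A+s^2V$, and put $\tilde f=R\circ\phi_s^1$. Then $\tilde f=f$ outside the annulus, and $\tilde f\to f$ in $C^\infty$ as $s\to0$.

Near $(A_0,0)$ the Hamiltonian is $\mathrm{const}\pm\frac12(X^2+s^2Y^2)$. Its orbits there are small ellipses of period $2\pi/s$. Since $R$ commutes with the flow, $\tilde f^k=R^k\circ\phi_s^k$. Take $s=2\pi/(qn)$ with $n$ a large integer. Every point near $(A_0,0)$, other than that point itself, then has minimal period $qn$.
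\end{proof}

The next lemma transfers this perturbation to the metric. Its proof is in Appendix \ref{app:NM}.

\begin{lemma}\label{realize}
Suppose that $L$ is conjugate to an irrational rotation. There are arbitrarily small closed discs $D\subset D'$ around $0$ with the following property. Let $\mathcal U$ be a neighbourhood of $0$ in $C^\infty(M)$. For every area-preserving map $\tilde f$ sufficiently close to $f_0$ in $C^\infty(D')$, there are $u\in\mathcal U$ and an area-preserving embedding $h$, close to the identity, such that
\[
f_u\circ h=h\circ\tilde f\quad\text{on }D .
\]
\end{lemma}

\subsection{Construction of resonant metrics}

\begin{proof}[Proof of Proposition \ref{dense}]
Start with a metric in $\cE$. Apply (ii), then Lemma \ref{island}, then Lemma \ref{realize}. We obtain an arbitrarily close metric $g$ whose return map has an open disc of points with a common large minimal period. Their orbits form a connected open set $\mathcal T\subset SM$ of closed geodesics. By the first variation formula these all have the same length $T$, and we may assume $T\ge8\pi$. Every normal Jacobi field along them is $T$-periodic. The number of zeros per period of a nonzero such field is thus constant on $\mathcal T\cup(-\mathcal T)$.

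Fix a geodesic $\gamma_1$ of $\mathcal T$, and let $M_r$ be the closed $r$-neighbourhood of its image. By compactness, as $r\to0$, the unit vectors whose entire geodesic lies in $M_r$ converge to the set of tangent vectors $\pm\dot\gamma_1$. For small $r$ they therefore lie in $\mathcal T\cup(-\mathcal T)$. On that set, the maximal distance $\Delta(\xi)$ from the geodesic of $\xi$ to $\gamma_1$ is a continuous function. Choose a small $r$ such that $\{\Delta=r\}$ is null, and put $\Omega=\{\Delta<r\}$. Then (R1) holds.

Let $x$ be close to a fixed simple point of $\gamma_1$. If $r$ is small, $\Omega\cap S_xM$ is a nonempty open set lying within angle $\pi/8$ of a single line. Hence $\kappa(x)>0$, and (R3) holds. Properties (R1) and (R3) are unaffected by changes of the metric outside $M_r$. It remains to find a small such change after which the closed geodesics that leave $M_r$ form a null set.

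Choose $u_k\in C_c^\infty(M\setminus M_r)$ spanning a dense subspace, with $\|u_k\|_{C^k}\le1$. For small $c\in\ell^1$, let $G_c^t$ be the geodesic flow of $(1+\sum c_ku_k)g$, viewed on the bundle of directions. Consider the map
\[
(c,\xi,t)\longmapsto(\xi,G_c^t\xi).
\]
Suppose that $\xi$ has minimal period $t$ and that its geodesic leaves $M_r$. Apply (i) on an arc outside $M_r$. Together with the variation of $t$, this shows that the map is a submersion at $(c,\xi,t)$. Now apply the parametric transversality theorem \cite{AR} on the open set where the map is a submersion. For a dense set of $c$, the map with $c$ fixed is transverse there to the diagonal. The pairs $(\xi,t)$ in question then lie in a one-dimensional manifold, whose projection to $SM$ is null. This gives (R2).
\end{proof}

\section{Second chaotic component: Proof of Proposition \ref{second}}\label{sec:second}

By \eqref{phi0} and Green's formula, for $\lambda_i,\lambda_j\in I$,
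\begin{equation}\label{green}
\int_M\langle\Phi'(\Sigma_0)v_i,v_j\rangle\,dx=c_0\Big(\frac{\lambda_j^2}{\lambda^2}-1\Big)\delta_{ij}=O\Big(\frac\eta\lambda\Big)\delta_{ij}.
\end{equation}
Put $W=\Phi'(\Sigma_\lambda)-\Phi'(\Sigma_0)$. Under \eqref{N} we have $\sup_x\|W(x)\|=O(d_\lambda)$.

\begin{proof}[Proof of \textup{(a)}]
By \eqref{unit}, the matrix $Q$ has $O(\lambda\eta)$ rows. Split \eqref{Q} according to $\Phi'(\Sigma_\lambda)=\Phi'(\Sigma_0)+W$. The first part has operator norm $O(1/\lambda)$, by \eqref{green}. The $v_j$ are orthogonal in $L^2(M)$ with bounded norms, so the second part has operator norm $O(d_\lambda/\eta)$. Hence $\sum Q_{ij}^2=O\big(\lambda\eta\,(\lambda^{-2}+d_\lambda^2\eta^{-2})\big)$, as claimed.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
We may assume $\delta\le\omega/6$. Let $\lambda$ be $\delta$-good. By Lemma \ref{resonant},
\begin{equation}\label{tau}
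\Sigma_\lambda=\Sigma_0+\tau S+o(1/\eta)\ \text{ in }L^1(M),\qquad\tau=\frac{\psi(\lambda+\eta)-\psi(\lambda)}{\eta}.
\end{equation}
Since $\eta\tau\in-\eta+\omega\Z$, we have
\begin{equation}\label{taubound}
\delta/\eta\le|\tau|\le\omega/\eta\le\tfrac14 .
\end{equation}
In particular $\Sigma_0+\tau S\ge\frac34\Sigma_0$.

Fix $\mu_n\in I$ and put $J=(\mu_n-\delta,\mu_n+\delta]\subset I$. By Lemma \ref{resonant} again,
\[
\Sigma^J:=\frac{2\pi}\lambda\sum_{\lambda_j\in J}v_j\otimes v_j=B+o(1)\ \text{ in }L^1(M),\qquad B=2\delta\,\Sigma_0+(\omega-2\delta)S,
\]
uniformly in $n$. By \eqref{Q}, \eqref{green} and $\eta/\lambda=o(1/\eta)$,
\[
\frac\eta\lambda\sum_{\lambda_j\in J}Q_{jj}=\int_M\tr\big(\Phi'(\Sigma_\lambda)\Sigma^J\big)\,dx=\int_M\tr(W\Sigma^J)\,dx+o(1/\eta).
\]
By Lemma \ref{uniform}, $W=O(1/\eta)$ uniformly, so we may replace $\Sigma^J$ by $B$. By \eqref{tau}, we may then replace $\Sigma_\lambda$ by $\Sigma_0+\tau S$ in $W$. Each step costs $o(1/\eta)$.

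Now $\tr(\Phi'(\Sigma_0)B)=0$ by \eqref{phi0}, and $\tr(\Phi'(\Sigma)\Sigma)=0$ for every $\Sigma$ by homogeneity. Writing $B=2\delta(\Sigma_0+\tau S)+(\omega-2\delta-2\delta\tau)S$, we get
\begin{equation}\label{trace}
\frac\eta\lambda\sum_{\lambda_j\in J}Q_{jj}=(\omega-2\delta-2\delta\tau)\int_M\partial_\tau\Phi\big(\Sigma_0+\tau S(x)\big)\,dx+o(1/\eta).
\end{equation}
The first factor is at least $\omega/2$.

The lower block of $S$ has eigenvalues $(m\pm\kappa)/2$. Computing $\Phi$ in polar coordinates, we find
\[
\Phi(\Sigma_0+\tau S)=\Phi(\Sigma_0)\,\mathsf F\Big(\frac{\tau\kappa}{1+\tau m}\Big),\qquad
\mathsf F(r)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+r\cos\theta}\,d\theta .
\]
The function $\mathsf F$ is even, and $\mathsf F''$ is bounded above by a negative constant on $(-1,1)$. Therefore
\[
\partial_\tau\Phi(\Sigma_0+\tau S)=\Phi(\Sigma_0)\,\mathsf F'\Big(\frac{\tau\kappa}{1+\tau m}\Big)\frac{\kappa}{(1+\tau m)^2}
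\]
has the sign of $-\tau$ wherever it is nonzero, and its absolute value is at least $c|\tau|\kappa^2$. So there is no cancellation in the integral in \eqref{trace}. By (R3) and \eqref{taubound}, for large $\lambda$,
\[
\Big|\sum_{\lambda_j\in J}Q_{jj}\Big|\ge c\lambda/\eta^2 .
\]
The interval $J$ contains $O(\lambda)$ frequencies, so the Cauchy--Schwarz inequality gives $\sum_{\lambda_j\in J}Q_{jj}^2\ge c\lambda/\eta^4$. There are at least $\eta/\omega-1\ge\eta$ disjoint intervals $J$ of this kind. Summing over them and using \eqref{Q} proves (b).
\end{proof}

\appendix

\section{Asymptotics for the covariance and its derivatives}\label{app:cov}

\subsection{Standard facts on the wave group}
Let $P=\sqrt{-\Delta_g}$ and $\hat\rho(t)=\int\rho(s)e^{-ist}ds$. Below, $A$ and $B$ are classical pseudodifferential operators of order zero with principal symbols $a$ and $b$. Let $Z_x(t_0)$ be the closed set of $\xi\in S_xM$ such that $\exp_x(t\xi)=x$ for some $0<|t|\le t_0$. We use the following consequences of the Fourier integral representation of $e^{-itP}$; see \cite{Ho,DG,So,SV}.
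\begin{enumerate}
\item[(F1)] Let $t\ne0$. The kernel of $Ae^{-itP}B^*$ is smooth near $(t,x,x)$ unless some direction of the microsupport of $B$ at $x$ returns to $x$ at time $t$. If $\hat\rho$ is smooth and supported in $[-t_0,t_0]$, and the microsupport of $B$ misses $Z_x(t_0)$, then, uniformly for $y$ near $x$,
\[
\sum_j\rho(\lambda-\lambda_j)A\varphi_j(y)\overline{B\varphi_j(y)}=\frac\lambda{2\pi}\hat\rho(0)\langle a\bar b\rangle_y+O(1).
\]
The condition on $B$ is empty when $t_0$ is less than the injectivity radius.
\item[(F2)] If $\hat\rho$ is smooth and supported within half the injectivity radius, then for all $s\in\R$
\[
|\nabla_x^k\nabla_y^{k'}\rho(s-P)(x,y)|\le C(1+|s|)^{1+k+k'}\big(1+|s|\,d(x,y)\big)^{-1/2}.
\]
\item[(F3)] If $B$ is microsupported in an open invariant set satisfying (R1), then for $k\in\Z$ the operator $e^{-ikTP}B$ is pseudodifferential, with principal symbol $e^{-ik\alpha}b$.
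\end{enumerate}

Fix $r_0\le1$ smaller than half the injectivity radius. The same $r_0$ works for all nearby metrics. Choose a real even $\rho_0$ with $\hat\rho_0$ smooth, supported in $[-r_0,r_0]$ and equal to $1$ on $[-r_0/2,r_0/2]$. Put
\[
e(s)=\one_{[0,\infty)}(s)-\int_{-\infty}^s\rho_0,\qquad R_A(x,\lambda)=\sum_je(\lambda-\lambda_j)|A\varphi_j(x)|^2 .
\]
The function $e$ decays rapidly and is odd away from $0$. Choose also an even Schwartz function $\rho_1\ge|e|+\one_{[-1,1]}$ with $\hat\rho_1$ supported in $[-r_0/2,r_0/2]$. It can be built as a rapidly convergent sum of translates of one nonnegative function with that Fourier support. By definition,
\begin{equation}\label{split}
\sum_{\lambda_j\le\lambda}|A\varphi_j(x)|^2=\int_{-\infty}^\lambda\sum_j\rho_0(s-\lambda_j)|A\varphi_j(x)|^2\,ds+R_A(x,\lambda).
\end{equation}
By (F1), for $\lambda\le s_1<s_2\le\lambda+\eta$,
\begin{equation}\label{window}
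\frac{2\pi}\lambda\sum_{s_1<\lambda_j\le s_2}|A\varphi_j(x)|^2=(s_2-s_1)\langle|a|^2\rangle_x+\frac{2\pi}\lambda\big(R_A(x,s_2)-R_A(x,s_1)\big)+O\Big(\frac{\eta^2}\lambda\Big).
\end{equation}

We apply this to $A=c+XP^{-1}$, where $c\in\R$, $X$ is a real vector field, and $P^{-1}$ is zero on constants. Then $|a|^2=c^2+\langle X,\xi\rangle^2$ on $SM$. By \eqref{unit}, replacing $A\varphi_j$ by $\langle(c,X),v_j\rangle$ changes the left side of \eqref{window} by $O(\eta^2/\lambda)$. By polarization, finitely many such operators determine the matrices in Lemmas \ref{uniform} and \ref{resonant}.

\subsection{Proof of Lemma \ref{uniform}}
We follow the method of \cite{SZ}. Put $z(g,t_0)=\sup_x\langle\one_{Z_x(t_0)}\rangle_x$. We claim that for $t_0\ge1$
\begin{equation}\label{SZ}
\limsup_{\lambda\to\infty}\,\sup_x\lambda^{-1}|R_A(x,\lambda)|\le C\|a\|_\infty^2\big(t_0^{-1}+z(g,t_0)^{1/2}\big),
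\end{equation}
where $C$ depends only on $r_0$. By compactness it suffices to consider points converging to a fixed $x$. Write $A=B_0+B_2$, where the microsupport of $B_0$ misses $Z_x(t_0)$, $|b_0|\le|a|$, and $\langle|b_2|^2\rangle_x\le\|a\|_\infty^2(z(g,t_0)+t_0^{-2})$.

The function $e(s)-e(t_0s)$ is Schwartz, has integral zero, and has Fourier transform supported in $[-t_0,t_0]$. Also $|e(t_0s)|\le\rho_1(t_0s)$. So (F1) gives $|R_{B_0}|\le C\|a\|_\infty^2\lambda/t_0+O(1)$. Next,
\[
|R_A-R_{B_0}|\le\sum_j\rho_1(\lambda-\lambda_j)\,|B_2\varphi_j|\,\big(|A\varphi_j|+|B_0\varphi_j|\big).
\]
By the Cauchy--Schwarz inequality and (F1), this is at most $C\lambda\|a\|_\infty\langle|b_2|^2\rangle_x^{1/2}+o(\lambda)$. This proves \eqref{SZ}.

The first two assertions of the lemma follow from \eqref{window} and \eqref{SZ}, since $z(g,t_0)=0$ for all $t_0$ when $g\in\mathcal R$. For the last one, note that a limit of geodesic loops of length at most $t_0$, for converging metrics, is again such a loop. Hence $z(\cdot,t_0)$ is upper semicontinuous. Given $g_0\in\mathcal R$, fix a large $t_0$. The right side of \eqref{SZ} is then small on a whole neighbourhood of $g_0$, and \eqref{N} holds there by \eqref{window}.\qed

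\subsection{Proof of Lemma \ref{resonant}}
Consider the vectors $\xi\in SM$ whose geodesic passes through the base point again in a different direction. Such a crossing is transverse, and a geodesic has only countably many transverse self-crossings. By Fubini's theorem in flow boxes, these vectors form a null set. Together with (R2), this gives the following for almost every $x$. Almost every direction in $S_xM\setminus\Omega$ never returns to $x$, and almost every direction in $S_xM\cap\Omega$ returns only at multiples of $T$. Fix such an $x$.

Let $\hat\rho$ be smooth and supported in $[-t_0,t_0]$, with $t_0\ge T$. Put $U_0=S_xM\setminus Z_x(t_0)$, and let $U_1$ be the set of directions in $S_xM\cap\Omega$ that return only at multiples of $T$. These are disjoint open sets whose union has full measure. Write $A=B_0+B_1+B_2$, where $B_1$ is microsupported in $\Omega$, the microsupport of $B_i$ at $x$ lies in $U_i$ for $i=0,1$, and $\langle|b_2|^2\rangle_x$ is as small as we wish.

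Insert this decomposition in the second factor of $\sum_j\rho(\lambda-\lambda_j)A\varphi_j(x)\overline{A\varphi_j(x)}$. The term with $B_0$ is given by (F1). The term with $B_2$ is at most $C\lambda\langle|b_2|^2\rangle_x^{1/2}+o(\lambda)$, as in the previous proof. The term with $B_1$ equals
\[
\frac1{2\pi}\int\hat\rho(t)e^{it\lambda}\,(Ae^{-itP}B_1^*)(x,x)\,dt .
\]
Times away from $T\Z$ contribute $O(1)$. Near $t=kT$, write $e^{-itP}B_1^*=e^{-i(t-kT)P}(e^{-ikTP}B_1^*)$. By (F3) and (F1), these times contribute
\[
\frac\lambda{2\pi}\hat\rho(kT)e^{ik(T\lambda-\alpha)}\langle a\bar b_1\rangle_x+O(1).
\]
Let $\langle|b_2|^2\rangle_x\to0$ and use Poisson summation. We obtain
\begin{equation}\label{poisson}
\frac{2\pi}\lambda\sum_j\rho(\lambda-\lambda_j)|A\varphi_j(x)|^2=\langle\one_{\Omega^c}|a|^2\rangle_x\int\rho+\langle\one_\Omega|a|^2\rangle_x\;\omega\sum_n\rho(\lambda-\mu_n)+o(1).
\end{equation}

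The left side and the main term are positive functionals of $\rho$, bounded by $C\sup_s(1+|s|)^3|\rho(s)|$. By density, \eqref{poisson} holds for all Schwartz $\rho$. Now squeeze $e$ between two Schwartz functions that agree with it outside an arbitrarily short interval around $0$. This extends \eqref{poisson} to $\rho=e$, provided $\lambda$ stays at distance at least $\delta$ from the $\mu_n$.

We have $\int e=0$. The periodic function $\omega\sum_ne(\lambda-\mu_n)$ has mean zero and jumps by $\omega$ at each $\mu_n$. Elsewhere its derivative is $-\omega\sum_n\rho_0(\lambda-\mu_n)=-1$. It therefore equals $\psi(\lambda)$, and
\begin{equation}\label{RA}
\frac{2\pi}\lambda R_A(x,\lambda)=\psi(\lambda)\langle\one_\Omega|a|^2\rangle_x+o(1).
\end{equation}
The left side is uniformly bounded by \eqref{SZ}, so \eqref{RA} also holds in $L^1(M)$. Inserting it in \eqref{window} proves the first assertion. For \eqref{twoterm}, take $A=\mathrm{Id}$ and integrate \eqref{split} over $M$. The first term on the right gives $\frac{\operatorname{Area}(M)}{4\pi}\lambda^2+o(\lambda)$, by \cite[Proposition 2.1]{DG}, because the subprincipal symbol of $P$ vanishes.\qed

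\subsection{Proof of Lemma \ref{L4}}
For rapidly decreasing weights $w_j\ge0$ we have
\[
\iint\Big|\sum_jw_j\,v_j(x)\otimes v_j(y)\Big|^4dx\,dy=\sum_{i,j,k,l}w_iw_jw_kw_l\Big(\int_M\langle v_i,v_j\rangle\langle v_k,v_l\rangle\,dx\Big)^2,
\]
which increases with each weight. We may thus replace the indicator of $I$ by the larger weight
\[
w(s)=\rho_1\big((s-\lambda)/\eta\big)+\rho_1\big((s+\lambda)/\eta\big).
\]
This function is even, and $\hat w$ is supported in $|t|\le r_0/(2\eta)$. By finite propagation speed, $w(P)(x,y)=0$ for $d(x,y)>1/\eta$. Moreover $w=w*\rho_0$, so $w(P)=\int w(s)\rho_0(s-P)\,ds$. By (F2),
\[
\frac1{\lambda\eta}\Big|\sum_jw(\lambda_j)\,v_j(x)\otimes v_j(y)\Big|\le C\big(1+\lambda\,d(x,y)\big)^{-1/2}.
\]
The integral in the lemma is therefore at most $C\int_0^{1/\eta}(1+\lambda r)^{-2}r\,dr=O(\lambda^{-2}\log(\lambda/\eta))$.\qed

\section{Technical results}\label{app:tech}

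\subsection{Proof of Proposition \ref{high}}
We separate singular from nonsingular pairs of cells, as in \cite{ORW,NPR}. For $U\subset M$, let $\cL(U)$ be the nodal length in $U$, and put $\cL^+(U)=\sum_{q\ge4}\cL(U)[q]$.

First, if $U$ has diameter $O(1/\lambda)$, then
\begin{equation}\label{cell}
\E[\cL(U)^2]=O(\lambda^{-2}).
\end{equation}
Indeed, rescale a chart by $\lambda$. By \eqref{unit} and \eqref{N}, the covariance then has bounded derivatives, and the value and gradient of the field are uniformly nondegenerate. On a short coordinate segment, the joint density of the values at $s$ and $t$ is $O(|s-t|^{-1})$. Given these two values, the derivatives along the segment at $s$ and $t$ have variance $O(|s-t|^2)$. By Rice's formula, the number of zeros on the segment has a bounded second moment. The nodal length is at most a constant times the integral of these numbers over horizontal and vertical segments, and \eqref{cell} follows.

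Next let $Y(x)=\Sigma_\lambda(x)^{-1/2}(F_\lambda(x),\lambda^{-1}\nabla F_\lambda(x))$, and let $h_\beta$ be the orthonormal Hermite polynomials on $\R^3$. The Kac--Rice formula with a polynomial weight gives the usual expansion
\[
\cL(U)[q]=\lambda\int_U\sum_{|\beta|=q}c_\beta(x)h_\beta(Y(x))\,dx,\qquad
c_\beta=\int_{\R^2}|w|\,h_\beta\big(\Sigma_\lambda^{-1/2}(0,w)\big)\,p_{\Sigma_\lambda}(0,w)\,dw .
\]
Cram\'er's inequality $|h_\beta(y)|\le Ce^{|y|^2/4}$ shows that the $c_\beta$ are uniformly bounded. The integrand therefore has variance $O(q^2)$. By Arcones' inequality \cite[Lemma 1]{Ar}, its values at $x$ and $y$ have covariance at most $Cq^2(C_1|\Gamma_\lambda(x,y)|)^q$ in absolute value. Put $c_1=1/(2C_1)$. If $|\Gamma_\lambda|\le c_1$ on $U\times U'$, summing over $q\ge4$ gives
\begin{equation}\label{pair}
\big|\E[\cL^+(U)\cL^+(U')]\big|\le C\lambda^2\iint_{U\times U'}|\Gamma_\lambda|^4 .
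\end{equation}

By \eqref{unit}, $|\Gamma_\lambda|$ is $O(\lambda)$-Lipschitz. Partition $M$ into cells of diameter at most $c_2/\lambda$ and area at least $c_3\lambda^{-2}$, with $c_2$ small. If $|\Gamma_\lambda|>c_1$ somewhere on a product $U\times U'$ of cells, then $|\Gamma_\lambda|\ge c_1/2$ on all of it. In that case \eqref{pair} follows from \eqref{cell}. Summing \eqref{pair} over all pairs of cells and using Lemma \ref{L4} completes the proof.\qed

\subsection{Proof of Lemma \ref{realize}}\label{app:NM}
We use the Nash--Moser theorem in Hamilton's form \cite[Theorem III.1.1.3]{Ha}: \emph{a smooth tame map between open subsets of tame Fr\'echet spaces is open if its derivative has a smooth tame family of right inverses.} Spaces of smooth functions on compact manifolds with boundary are tame. Products, compositions, inversion of diffeomorphisms and solution of ordinary differential equations are smooth tame operations; see \cite[Part II]{Ha}. We keep the notation of Section \ref{sec:return}.

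\smallskip
\emph{Step 1: covering all directions.} Write $[\xi]\in\R P^1$ for the line through $\xi\ne0$. Since $\det(\jj,\jj')=1$, we can shrink $J^*$ so that $t\mapsto[\jj(t)]$ embeds it in $\R P^1$. Fix an open interval $J$ whose closure lies in the interior of $J^*$. Put $\jj_k=(L^k)^\top\jj$, so that $\det(\jj_k,\jj_k')=1$. The matrix $L^\top$ acts minimally on $\R P^1$. Hence, for some $n$, the open arcs $[\jj_k(J)]$, $0\le k<n$, cover $\R P^1$. Choose a subordinate partition of unity $\pi_k$, and define $\beta_k\in C_c^\infty(J)$ by $\beta_k(t)=\pi_k([\jj_k(t)])$.

\smallskip
\emph{Step 2: rescaling.} Let $B_r$ be the closed ball of radius $r$ for an $L$-invariant Euclidean norm. Choose $R$ with $|\langle\jj(t),z\rangle|<R-1$ on $J^*\times B_{12}$. Let $\chi$ be smooth, compactly supported in the interior of $J^*\times\R$, and equal to $1$ on $J\times[-R,R]$. Let $\Pi$ be a closed disc containing its support. For $v\in C^\infty(\Pi)$ and small $\epsilon>0$, take
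\[
u(t,y)=-2\epsilon^2(\chi v)(t,y/\epsilon).
\]
In the variables $z/\epsilon$, which we again call $z=(y,p)$, the Hamiltonian is
\[
\epsilon^{-2}\Big(1-a(t,\epsilon y)\sqrt{1-\epsilon^2(p^2+2\chi v)}\Big).
\]
It extends smoothly to $\epsilon=0$, where it equals $\frac12(p^2+Ky^2)+\chi v$.

Write $f_v$ for the rescaled return map, and $Y_v(t,z)$ for the $y$-component of the trajectory from $z$. By \eqref{ham}, a variation $w$ of $v$ supported in $\{t\in J\}$ gives, on $B_{12}$,
\[
\ham(f_v)(z)=\mathcal X_vw(z):=\int_Jm_v(t,z)\,w\big(t,Y_v(t,z)\big)\,dt .
\]
Here $m_v$ is the value of $a(t,\epsilon y)(1-\epsilon^2(p^2+2\chi v))^{-1/2}$ along the trajectory. As $(\epsilon,v)\to0$,
\begin{equation}\label{limit}
f_v\to L,\qquad Y_v(t,z)\to\langle\jj(t),z\rangle,\qquad m_v\to1\qquad\text{in }C^\infty .
\end{equation}
We shall need only finitely many smallness conditions in \eqref{limit}. We fix $\epsilon>0$ and a neighbourhood of $v=0$ for which they hold. In particular $f_v^k(B_{10})\subset B_{11}$ for $k\le n$.

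\smallskip
\emph{Step 3: the linearized equation.} Given $\Theta\in C^\infty(B_4)$, we find $w$ supported in $\{t\in J\}$ and $\Xi\in C^\infty(B_{10})$ such that
\begin{equation}\label{cohom}
\mathcal X_vw+\Xi-\Xi\circ f_v=\Theta\quad\text{on }B_3 .
\end{equation}
They will be linear in $\Theta$, and smooth and tame in $(v,\Theta)$. It suffices to solve
\begin{equation}\label{iter}
\sum_{k<n}(\mathcal X_vw_k)\circ f_v^k=\Theta\quad\text{on }B_3 .
\end{equation}
Indeed, $w=\sum_kw_k$ and $\Xi=-\sum_k\sum_{i<k}(\mathcal X_vw_k)\circ f_v^i$ then satisfy \eqref{cohom}.

Put $Y_k(t,z)=Y_v(t,f_v^kz)$ and $m_k(t,z)=m_v(t,f_v^kz)$. Fix a cutoff $\zeta$, supported in the interior of $B_4$ and equal to $1$ on $B_3$. For $\Psi\in C^\infty(B_4)$ define
\[
w_k(t,y)=\frac{\beta_k(t)}{(2\pi)^2}\int_\R\int e^{i\sigma(y-Y_k(t,z'))}(\zeta\Psi)(z')\,dz'\,|\sigma|\,d\sigma .
\]
Thus $w_k$ is $\frac{\beta_k}{2\pi}|D_y|$ applied to the push-forward of $\zeta\Psi\,dz'$ by the submersion $Y_k(t,\cdot)$. That push-forward is computed by changing to the coordinates $(Y_k(t,z'),\langle\jj_k'(t),z'\rangle)$ and integrating in the second one. Hence $w_k$ is real and smooth, and it is a smooth tame function of $(v,\Psi)$.

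Write
\[
Y_k(t,z)-Y_k(t,z')=\langle V_k,z-z'\rangle,\qquad V_k(t,z,z')=\int_0^1\nabla_zY_k\big(t,z'+s(z-z')\big)\,ds .
\]
By \eqref{limit}, $V_k$ is close to $\jj_k(t)$. For fixed $z,z'\in B_4$, the map $(\sigma,t)\mapsto\xi=\sigma V_k$ is therefore a diffeomorphism from $(\R\setminus\{0\})\times J^*$ onto a double cone. Its Jacobian is $|\sigma|\det(V_k,\partial_tV_k)$. With this change of variables, the left side of \eqref{iter} becomes $\Op(A_v)(\zeta\Psi)$, where
\[
\Op(b)\Psi(z)=\frac1{(2\pi)^2}\iint e^{i\langle\xi,z-z'\rangle}b(z,z',[\xi])\Psi(z')\,dz'\,d\xi,
\qquad
A_v=\sum_{k<n}\frac{\beta_km_k}{\det(V_k,\partial_tV_k)} .
\]
The $k$th term of $A_v$ is evaluated at the unique $t\in J^*$ with $[V_k]=[\xi]$, and it is zero if there is no such $t$. To justify the change of variables, insert a smooth cutoff in $\sigma$, and remove it after integrating by parts in $z'$.

The amplitude $A_v$ is smooth on $B_4\times B_4\times\R P^1$, and it depends smoothly and tamely on $v$. For the limiting data in \eqref{limit} it equals $\sum_k\pi_k=1$. So
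\[
b_v=\zeta(z)\zeta(z')(A_v-1)
\]
can be made as small as we wish in $C^5$. Equation \eqref{iter} holds as soon as
\begin{equation}\label{fred}
\Psi+\Op(b_v)\Psi=\Theta\quad\text{on }B_4 .
\end{equation}

For amplitudes $b$ supported, in $(z,z')$, in the interior of $B_4\times B_4$, we have
\begin{equation}\label{op}
\|\Op(b)\|_{L^2\to L^2}\le C\|b\|_{C^5},\qquad
\partial_{z_i}\Op(b)\Psi=\Op(b)\partial_{z_i}\Psi+\Op\big((\partial_{z_i}+\partial_{z_i'})b\big)\Psi .
\end{equation}
For the first bound, take the Fourier transform of $b$ in the four variables $(z,z')$. This writes $\Op(b)$ as an absolutely convergent integral of bounded Fourier multipliers, composed on both sides with modulations. The identity follows by integration by parts.

We may assume that $\|\Op(b_v)\|_{L^2\to L^2}\le\frac12$, and we solve \eqref{fred} by a Neumann series. By \eqref{op} and Leibniz' rule, its $j$th term has $H^r$ norm $O_r(j^r2^{-j})$, so $\Psi$ is smooth. Differentiating \eqref{fred} gives
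\[
\|\Psi\|_{H^r}\le C_r\Big(\|\Theta\|_{H^r}+\sum_{i<r}\|b_v\|_{C^{5+r-i}}\|\Psi\|_{H^i}\Big).
\]
Since $\|b_v\|_{C^5}$ is bounded, induction and interpolation yield
\[
\|\Psi\|_{H^r}\le C_r\big(\|\Theta\|_{H^r}+\|b_v\|_{C^{5+r}}\|\Theta\|_{L^2}\big).
\]
The map $(v,\Theta)\mapsto\Psi$ is thus tame, and it is continuous by the resolvent identity. By \cite[Theorem II.3.1.1]{Ha}, it is smooth tame. This completes the solution of \eqref{cohom}.

\smallskip
\emph{Step 4: the nonlinear equation.} An area-preserving map $\phi(y,p)=(Y,P)$ close to the identity has a generating function $S_\phi$, defined up to a constant by
\[
Y=y+\partial_2S_\phi(y,P),\qquad p=P+\partial_1S_\phi(y,P).
\]
Put $\iota_\phi(y,p)=(y,P)$. For a family of such maps, differentiating these relations gives the Hamilton--Jacobi identity $\dot S_\phi\circ\iota_\phi=\ham(\phi)$.

For small $G\in C^\infty(B_9)$, let $h_G$ be the map with generating function $G$; it is defined on $B_8$. The map $\phi=f_0^{-1}\circ h_G^{-1}\circ f_v\circ h_G$ is defined on $B_6$. Put
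\[
\mathcal P(v,G)=S_\phi|_{B_2}\in C^\infty(B_2)/\R .
\]
This is a smooth tame map near $(0,0)$, and $\mathcal P(0,0)=0$. Consider a variation $(w,\dot G)$ with $w$ supported in $\{t\in J\}$ and
\begin{equation}\label{Gdot}
\dot G(y,P)=\Xi\big(y+\partial_2G(y,P),P\big),\qquad\Xi\in C^\infty(B_{10}).
\end{equation}
Then $\ham(h_G)=\Xi\circ h_G$. Applying \eqref{ham} to $h_G\circ f_0\circ\phi=f_v\circ h_G$, we obtain
\[
\dot S_\phi\circ\iota_\phi=\big(\mathcal X_vw+\Xi-\Xi\circ f_v\big)\circ h_G .
\]

Given $\dot S\in C^\infty(B_2)/\R$, normalize it by $\dot S(0)=0$ and extend it to $B_5$ by a fixed Seeley extension operator. Put $\Theta=\dot S\circ\iota_\phi\circ h_G^{-1}$ on $B_4$. Solve \eqref{cohom}, and define $\dot G$ by \eqref{Gdot}. Since $h_G\circ\iota_\phi^{-1}(B_2)\subset B_3$, we get $D\mathcal P(v,G)(w,\dot G)=\dot S$. This is a smooth tame family of right inverses, so $\mathcal P$ is open near $(0,0)$.

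Hence, if the rescaled map $\tilde f$ is close enough to $f_0$ in $C^\infty(B_{12})$, there is $(v,G)$ in any prescribed neighbourhood of $(0,0)$ with $\mathcal P(v,G)=S_{f_0^{-1}\circ\tilde f}|_{B_2}$. Then $f_v\circ h_G=h_G\circ\tilde f$ on $B_1$. Since $\epsilon$ is fixed, $u\to0$ in $C^\infty(M)$ as $v\to0$. The lemma follows with $D=\epsilon B_1$ and $D'=\epsilon B_{12}$.\qed

\begin{thebibliography}{99}

\bibitem{AR} R. Abraham and J. Robbin, \emph{Transversal mappings and flows}, Benjamin, 1967.

\bibitem{Ar} M. A. Arcones, Limit theorems for nonlinear functionals of a stationary Gaussian sequence of vectors, \emph{Ann. Probab.} 22 (1994).

\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.

\bibitem{Be77} M. V. Berry, Regular and irregular semiclassical wavefunctions, \emph{J. Phys. A} 10 (1977).

\bibitem{Be02} M. V. Berry, Statistics of nodal lines and points in chaotic quantum billiards: perimeter corrections, fluctuations, curvature, \emph{J. Phys. A} 35 (2002).

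\bibitem{Bey} G. Beylkin, The inversion problem and applications of the generalized Radon transform, \emph{Comm. Pure Appl. Math.} 37 (1984).

\bibitem{CG1} Y. Canzani and J. Galkowski, Weyl remainders: an application of geodesic beams, \emph{Invent. Math.} 232 (2023); arXiv:2010.03969.

\bibitem{CG2} Y. Canzani and J. Galkowski, Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant, arXiv:2204.11921.

\bibitem{CH} Y. Canzani and B. Hanin, Local universality for zeros and critical points of monochromatic random waves, \emph{Comm. Math. Phys.} 378 (2020).

\bibitem{CM} G. Contreras and M. Mazzucchelli, Proof of the $C^2$-stability conjecture for geodesic flows of closed surfaces, \emph{Duke Math. J.} 173 (2024).

\bibitem{DNPR} G. Dierickx, I. Nourdin, G. Peccati and M. Rossi, Small scale CLTs for the nodal length of monochromatic waves, \emph{Comm. Math. Phys.} 397 (2023).

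\bibitem{DG} J. J. Duistermaat and V. Guillemin, The spectrum of positive elliptic operators and periodic bicharacteristics, \emph{Invent. Math.} 29 (1975).

\bibitem{GT} V. Gelfreich and D. Turaev, Universal dynamics in a neighborhood of a generic elliptic periodic point, \emph{Regul. Chaotic Dyn.} 15 (2010).

\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps, \emph{Nonlinearity} 20 (2007).

\bibitem{Gu} V. Guillemin, The Radon transform on Zoll surfaces, \emph{Adv. Math.} 22 (1976).

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982).

\bibitem{Ho} L. H\"ormander, The spectral function of an elliptic operator, \emph{Acta Math.} 121 (1968).

\bibitem{Ka} V. Kaloshin, Generic diffeomorphisms with superexponential growth of number of periodic orbits, \emph{Comm. Math. Phys.} 211 (2000).

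\bibitem{KT} W. Klingenberg and F. Takens, Generic properties of geodesic flows, \emph{Math. Ann.} 197 (1972).

\bibitem{KKW} M. Krishnapur, P. Kurlberg and I. Wigman, Nodal length fluctuations for arithmetic random waves, \emph{Ann. of Math.} 177 (2013).

\bibitem{MRW} D. Marinucci, M. Rossi and I. Wigman, The asymptotic equivalence of the sample trispectrum and the nodal length for random spherical harmonics, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).

\bibitem{NPR} I. Nourdin, G. Peccati and M. Rossi, Nodal statistics of planar random waves, \emph{Comm. Math. Phys.} 369 (2019).

\bibitem{ORW} F. Oravecz, Z. Rudnick and I. Wigman, The Leray measure of nodal sets for random eigenfunctions on the torus, \emph{Ann. Inst. Fourier} 58 (2008).

\bibitem{PLE} \emph{Positive Liouville entropy near the round two-sphere}, preprint, arXiv:2612.10547.

\bibitem{SV} Yu. Safarov and D. Vassiliev, \emph{The asymptotic distribution of eigenvalues of partial differential operators}, Amer. Math. Soc., 1997.

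\bibitem{So} C. D. Sogge, \emph{Fourier integrals in classical analysis}, 2nd ed., Cambridge Univ. Press, 2017.

\bibitem{SZ} C. D. Sogge and S. Zelditch, Riemannian manifolds with maximal eigenfunction growth, \emph{Duke Math. J.} 114 (2002).

\bibitem{ST1} M. Stecconi and A. P. Todino, New chaos decomposition of Gaussian nodal volumes, arXiv:2505.22350.

\bibitem{ST2} M. Stecconi and A. P. Todino, Statistics on Yau's conjecture: Variance asymptotics, arXiv:2607.09946.

\bibitem{To} A. P. Todino, No smooth phase transition for the nodal length of band-limited spherical random fields, arXiv:2302.01156 (February 2023).

\bibitem{W} I. Wigman, Fluctuations of the nodal length of random spherical harmonics, \emph{Comm. Math. Phys.} 298 (2010).

\bibitem{Z} S. Zelditch, Real and complex zeros of Riemannian random waves, \emph{Contemp. Math.} 484 (2009).

\end{thebibliography}

\end{document}
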